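\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\id{{\sf id}}
\def\tr{{\rm tr}\,}
\def\dv{{\rm div}\,}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Irrationally elliptic fixed points]{Dynamics of area preserving maps near irrationally elliptic fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irrationally elliptic fixed point of a sufficiently smooth area preserving surface map attracts no orbit. No arithmetic or non-degeneracy condition is assumed, and periodic points are allowed. This answers a question of Fayad and Krikorian. Moreover, when the fixed point is unstable, a sequence of iterates converges to the identity on every small invariant continuum containing it, as happens on the hedgehogs of holomorphic germs.
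\end{abstract}

\maketitle

\section{Introduction}

Bracci and Zaitsev \cite{BZ} and Bracci, Raissy and Zaitsev \cite{BRZ} used the method of shadows to construct orbits converging to a resonant fixed point. This paper concerns a problem of conservative dynamics: can an orbit converge to an elliptic fixed point with irrational rotation number? For holomorphic germs in one variable it cannot, by a theorem of P\'erez-Marco \cite{PM1, PM2}. For smooth symplectic maps of $\R^6$ it can, by examples of Fayad, Marco and Sauzin \cite{FMS}. The case of smooth area preserving maps of a surface is left open in \cite{FMS}, and it is posed as a question by Fayad and Krikorian in \cite[Section 3.2]{FK2}. It is the case we settle here.

Let $f$ be a germ of area preserving diffeomorphism of $\R^2$ fixing the origin. We call $0$ {\sl irrationally elliptic} if the eigenvalues of $Df(0)$ are $e^{\pm2\pi i\alpha}$ with $\alpha\in\R\setminus\Q$. We call it {\sl unstable} if some neighborhood of $0$ contains no forward invariant neighborhood of $0$.

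Converging orbits are ruled out when $0$ is surrounded by arbitrarily small invariant curves. This happens if the Birkhoff normal form is not linear (Moser \cite{Mo}), if $f$ is $C^\infty$ and $\alpha$ is Diophantine (Herman, see \cite{FK1}), and if $f$ is analytic and $\alpha$ is a Brjuno number (R\"ussmann \cite{Ru}). In the remaining case such curves need not exist, as the examples of Anosov and Katok \cite{AK} show. The results known there concern {\sl pseudo-rotations}, that is, area preserving maps of the whole disc with a single periodic point. Bramham \cite{Br} showed that their iterates accumulate on the identity when $\alpha$ is sufficiently Liouville. Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} showed that this holds near the center for every $\alpha$ when the map is analytic. The almost reducibility of smooth pseudo-rotations close to the identity, due to Avila and Krikorian, is announced in \cite[Section 3.1]{FK2}. Our main result needs none of these hypotheses, and to our knowledge it is new even for analytic germs.

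\begin{theorem}\label{mainintro}
There exists $r\in\N$ with the following property. Let $f$ be a germ of area preserving $C^r$ diffeomorphism of $\R^2$ with an irrationally elliptic fixed point at $0$. Then no forward or backward orbit of a point $z\ne0$ converges to $0$.
\end{theorem}

This follows from a rigidity statement, valid for the same $r$.

\begin{theorem}\label{rigid}
Let $f$ be as in Theorem \ref{mainintro}. There is a neighborhood $U$ of $0$ with the following property. Let $K\subset U$ be a compact set with $0\in K$ and $f(K)\subset K$, and assume that either
\begin{enumerate}
\item $K$ is the closure of a forward orbit, or
\item $K$ is connected and $0$ is unstable.
\end{enumerate}
Then there are integers $Q_n\to\infty$ such that $f^{Q_n}\to\id$ uniformly on $K$.
\end{theorem}

In \cite{BRZ} one looks for a projection, given there by the resonant monomials, whose fibers form a foliation invariant up to any fixed order. The map induced on the leaf space is tangent to the identity, its first non-trivial jet is the {\sl parabolic shadow}, and attraction is decided by the shadow together with a condition on the motion along the leaves. In our setting the resonant monomial is $z\bar z$, and the induced map is formally the identity. So attraction could only occur beyond all orders, and the results of \cite{BRZ} do not apply.

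We work instead with iterates $g=f^Q$ whose rotation angle $\eta$ is very small. A loose analogue of the projection is a function $H$, the {\sl Hamiltonian shadow} of $g$. Its closed level curves are invariant up to a high power of $\eta$, and the motion along them is described by their period. The period must be almost constant, since otherwise the twist theorem gives an invariant curve. This keeps the level curves away from the saddles of $H$, and yields bounds which are polynomial in $1/\eta$ however small $\eta$ is. With these bounds we can pass to a further iterate and start again.

Several ingredients come from elsewhere. The approximation of maps close to the identity by flows goes back to Neishtadt \cite{Ne} and Benettin and Giorgilli \cite{BG}; we use a Hamiltonian variant of the interpolating vector fields of Gelfreich and Vieiro \cite{GV}. That the displacement is bounded by a power of the rotation number is proved for pseudo-rotations in \cite{AFLXZ}, and, according to \cite{FK2}, it is combined with renormalization in the work of Avila and Krikorian. The observation that an orbit crossing an almost invariant curve must follow it is modeled on P\'erez-Marco's quasi-invariant curves.

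\medskip

The paper is organized as follows. Section \ref{preli} collects the facts on maps close to the identity that we need. In Section \ref{3} we introduce almost parabolic pairs and their shadows. Section \ref{4} contains the inductive step (Theorem \ref{step}) and the proofs of Theorems \ref{mainintro} and \ref{rigid}. In Section \ref{final} we derive consequences for Hamiltonian flows and for hedgehogs.

\section{Preliminaries on maps close to the identity}\label{preli}

We write $B(z,s)$ for the open disc, $N_s(V):=\bigcup_{z\in V}B(z,s)$, and $\|F\|_{C^k(V)}:=\max_{j\le k}\sup_V\|D^jF\|$. Let $\omega=dx\wedge dy$. The Hamiltonian field $X_H$ is defined by $\omega(X_H,\cdot)=dH$. Thus $|X_H|=|\nabla H|$, $\tr DX_H=0$ and $\det DX_H=\det D^2H$. On a disc of fixed radius we have the interpolation inequalities
\begin{equation}\label{interp}
\|F\|_{C^k}\le C(\|F\|_{C^0}+\|D^kF\|_{C^0}),\qquad \|F\|_{C^k}\le C\|F\|_{C^0}^{1/2}\|F\|_{C^{2k}}^{1/2}.
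\end{equation}

The only deep result that we use is the twist theorem. Let $\T=\R/\Z$.

\begin{theorem}[Moser \cite{Mo}]\label{Moser}
There exist $\ell\in\N$ and $\delta_0>0$ with the following property. Let $F\colon\T\times[-1,1]\to\T\times\R$ be an embedding which is $\delta_0$-close in $C^\ell$ to $(\theta,y)\mapsto(\theta+\beta+y,y)$ for some $\beta\in\T$. Assume that every simple closed curve which is not null-homotopic meets its image. Then $F$ has an invariant curve which is the graph of a continuous function $\T\to[-1,1]$.
\end{theorem}

\begin{lemma}\label{comp}
Given $k\ge1$ and $s>0$, there is $C$ such that the following holds. If $\|F_j-\id\|_{C^k(N_s(V))}\le\delta$ for $0\le j<q$, and $Cq\delta\le1$, then $F_{q-1}\circ\dots\circ F_0$ is defined on $V$ and is $Cq\delta$-close to $\id$ in $C^k(V)$.
\end{lemma}

\begin{proof}
If $\|G-\id\|_{C^k}\le1$, the chain rule gives $\|F\circ G-\id\|_{C^k}\le\|G-\id\|_{C^k}+C\|F-\id\|_{C^k}$. Now use induction on $q$.
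\end{proof}

The next lemma shows that a vector field is small in suitable coordinates as soon as its value and its eigenvalues are small at one point, even if its differential is not.

\begin{lemma}\label{box}
Let $0<\mu<1$, $k\ge2$, and let $v$ be a vector field with $\|v\|_{C^k(B(z,\mu^2))}\le1$. Assume that
\[
|v(z)|\le C_0\mu^4,\qquad |\tr Dv(z)|\le C_0\mu,\qquad |\det Dv(z)|\le C_0\mu^2 .
\]
Then there is an invertible linear map $L$ with $\|L\|\le\mu^2$ such that $\tilde v(w):=L^{-1}v(z+Lw)$ satisfies $\|\tilde v\|_{C^k(B(0,1))}\le C\mu$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $\sigma_1\ge\sigma_2$ be the singular values of $Dv(z)$. If $\sigma_1\le\mu$, take $L=\mu^2I$. Otherwise $\sigma_2\le C_0\mu^2/\sigma_1\le C_0\mu$. Choose an orthonormal basis whose first vector has an image of length $\sigma_2$. The entries $v_{ij}$ of $Dv(z)$ then satisfy $|v_{11}|,|v_{21}|\le\sigma_2$, $|v_{12}|\le\sigma_1$ and $|v_{22}|\le2C_0\mu$. Take $L=\mu^2\,{\rm Diag}(1,\mu/\sigma_1)$.

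In both cases $\|D\tilde v(0)\|\le C\mu$ and $\|L^{-1}\|\le\mu^{-3}$. Hence $|\tilde v(0)|\le C_0\mu$, and $\|D^j\tilde v\|\le\mu^{2j-3}\le\mu$ for $2\le j\le k$.
\end{proof}

Fix $m\ge2$ and let $c_0,\dots,c_m$ be the numbers such that $\sum c_jP(j)=P'(0)$ for all polynomials $P$ of degree at most $m$. By Taylor's formula,
\begin{equation}\label{numder}
\Big|\sum c_j\,u(j)-u'(0)\Big|\le C\sup_{[0,m]}|u^{(m+1)}|
\end{equation}
for every $u\in C^{m+1}[0,m]$. To an area preserving diffeomorphism $g$ of $\R^2$ we associate the vector field
\begin{equation}\label{Y}
Y_g:=\frac12\sum_{j=0}^mc_j\,\big(I+(Dg^j)^{-1}\big)(g^j-\id).
\end{equation}
This definition commutes with affine changes of coordinates.

\begin{lemma}\label{flow}
Let $g$ be of class $C^r$, $r\ge2m+2$. The form $\omega(Y_g,\cdot)$ is closed. If $\|g-\id\|_{C^r(B(0,1))}\le\delta$ with $\delta$ small, then the time-one map of $Y_g$ sends $0$ to $g(0)+O(\delta^{m+1})$. The constants depend only on $m$ and $r$.
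\end{lemma}

\begin{proof}
Since $Dg^j$ preserves $\omega$, we have
\begin{equation}\label{Poincare}
\omega(Y_g,\cdot)=\frac12\sum c_j\,\omega\big(g^j-\id,\,d(g^j+\id)\big).
\end{equation}
Writing $g^j=(\xi,\zeta)$, the $j$-th form is Poincar\'e's form $(\xi-x)\,d(\zeta+y)-(\zeta-y)\,d(\xi+x)$. Its differential is $2\,d\xi\wedge d\zeta-2\,dx\wedge dy=0$.

Put $\Delta F:=F\circ g-F$. This operator gains a factor $C\delta$ at the cost of one derivative. Hence $\Delta^k\id=O(\delta^k)$ in $C^{m+2}(B(0,1/2))$ for $1\le k\le m+1$. Consider Newton's polynomial
\[
\gamma_t:=\sum_{k=0}^m\binom tk\Delta^k\id,\qquad X:=\partial_t\gamma_t|_{t=0}=\sum c_jg^j .
\]
Then $\gamma_j=g^j$ for $0\le j\le m$, and $\partial_t^k\gamma_t=O(\delta^k)$ in $C^{m+2}$ for $k\ge1$ and $t\in[0,m]$. Apply \eqref{numder} to $u(t)=\frac12\omega(\gamma_t-\id,d(\gamma_t+\id))$. Since $u'(0)=\omega(X,\cdot)$ and $u^{(m+1)}=O(\delta^{m+1})$, formula \eqref{Poincare} gives $Y_g=X+O(\delta^{m+1})$.

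Now let $e(t):=\partial_t\gamma_t(0)-X(\gamma_t(0))$. By the chain rule, $e^{(m+1)}=O(\delta^{m+1})$ on $[0,m]$. For integers $0\le j\le m$ we have
\[
e(j)=\sum_ic_i\big(\gamma_{i+j}(0)-g^{i+j}(0)\big)=O(\delta^{m+1}),
\]
because each difference is a linear combination of values of $\Delta^{m+1}\id$ along the orbit of $0$. Therefore $e=O(\delta^{m+1})$ on $[0,m]$. So $t\mapsto\gamma_t(0)$ joins $0$ to $g(0)$ in time one and solves $\dot z=Y_g(z)+O(\delta^{m+1})$. Gronwall's lemma ends the proof.
\end{proof}

\section{Almost parabolic pairs and their shadows}\label{3}

We first fix the constants. Set
\[
b:=101,\qquad a:=2b+7,\qquad d:=20a+30,\qquad M:=d+2a+2 .
\]
Let $p\ge M+a+\ell$ be an integer, large enough for the proof of Lemma \ref{notwist}. Set $m:=40p$ and $r:=2m+2$. Next choose $\eps_0>0$ small, and finally $\eta_0>0$ small in terms of all the previous constants. From now on $C$ and the constants in $O(\cdot)$ depend only on $r$. In particular $C\eta\le1$ whenever $\eta\le\eta_0$, and the same holds with any fixed positive power of $\eta$.

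\begin{definition}\label{tied}
Let $g$ be an area preserving diffeomorphism of $\R^2$ fixing $0$. Let $K\ne\{0\}$ be a compact set with $0\in K$ and $g(K)\subset K$, and put $R(K):=\max_K|z|$. We say that $K$ is {\sl tied to the origin} if the following holds for every $n\ge1$ and every closed Jordan domain $D\subset B(0,2R(K))$ which contains $0$ in its interior and does not contain $K$:
\begin{enumerate}
\item[(T1)] $g^n(D)\ne D$;
\item[(T2)] either $K$ meets $\partial D$, or there is $y\in K\setminus D$ with $g^n(y)\in D$.
\end{enumerate}
\end{definition}

This property is preserved by dilations and by passing to an iterate of $g$.

\begin{definition}\label{almost}
A pair $(g,K)$, with $g$ of class $C^r$ and $K$ tied to the origin, is {\sl almost parabolic of angle $\eta$} if $Dg(0)$ has eigenvalues $e^{\pm i\eta}$, where $0<\eta\le\eta_0$ and $\eta/\pi\notin\Q$, and
\[
1\le R(K)\le\eta^{-1/10},\qquad \|g-\id\|_{C^r(N_1(K))}\le\eps_0 .
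\]
\end{definition}

Note that $\eta$ may be arbitrarily small compared with the size of $g-\id$. In the rest of this section $(g,K)$ is an almost parabolic pair of angle $\eta$.

\begin{proposition}\label{shadow}
There is a $C^\infty$ function $H$, with Hamiltonian flow $\phi^t$, such that:
\begin{enumerate}
\item $H(0)=0$, $\nabla H(0)=0$ and $\det D^2H(0)=\eta^2+O(\eta^m)$;
\item on $N_{1/2}(K)$ we have $\|D^kH\|\le1$ for $1\le k\le r$, and $\|D^{r+1}H\|\le\eta^{-m}$;
\item if $z\in N_{3/8}(K)$, $|\nabla H(z)|\le\eta^{1/10}$ and $|\det D^2H(z)|\le\eta^{1/20}$, then $|g(z)-\phi^1(z)|\le\eta^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{flow}, $Y:=Y_g$ is the Hamiltonian field of a $C^r$ function $H_0$. We have $Y(0)=0$ and $\|Y\|_{C^{r-1}(N_{3/4}(K))}\le C\eps_0$. Let $H$ be obtained by mollifying $H_0$ at scale $\eta^m$ and subtracting the Taylor polynomial of degree one at $0$. Then (2) holds if $\eps_0$ is small, and
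\begin{equation}\label{moll}
\|X_H-Y\|_{C^1(N_{1/2}(K))}\le C\eta^m .
\end{equation}
The matrix $DY(0)=\frac12\sum c_j(Dg(0)^j-Dg(0)^{-j})$ has eigenvalues $\pm i\sum c_j\sin j\eta=\pm i(\eta+O(\eta^{m+1}))$, by \eqref{numder}. This gives (1).

Put $v:=g-\id$. Then $g^j-\id=A_jv$, where
\[
A_j(z)=\sum_{i<j}\int_0^1Dg^i(z+sv(z))\,ds
\]
is $C\eps_0$-close to $jI$ in $C^1$. Since $\sum jc_j=1$, formula \eqref{Y} gives $Y=A_*v$, with $A_*$ a matrix function $C\eps_0$-close to $I$ in $C^1$. Let $z$ be as in (3), and let $\mu:=\eta^{1/40}$. By \eqref{moll} we get $|v(z)|\le C\mu^4$ and $|\det Dv(z)|\le C\mu^2$. Moreover $\tr Dv=-\det Dv$, because $\det Dg=1$. In the affine coordinates given by Lemma \ref{box}, $g$ is therefore $C\mu$-close to the identity in $C^r(B(0,1))$. By Lemma \ref{flow}, the time-one map of $Y$ sends $z$ to $g(z)+O(\mu^{m+1})$. As $\mu^m=\eta^p$, (3) follows from \eqref{moll}.
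\end{proof}

\begin{definition}
We call $H$ a {\sl Hamiltonian shadow} of $(g,K)$.
\end{definition}

Changing the signs of both $\omega$ and $H$ does not affect $\phi^t$, so we may assume that $D^2H(0)$ is positive definite. Let $D_E$ be the connected component of $0$ in $\{z\in N_{1/2}(K):H(z)\le E\}$. We call $E>0$ {\sl regular} if $D_E$ is compact and contains no critical point of $H$ other than $0$. In this case $D_E$ is a closed disc on which $H\ge0$, and $D_E\setminus\{0\}$ is foliated by the closed orbits $\Gamma_e:=\partial D_e$, $0<e\le E$. Let $T(e)$ be the period of $\Gamma_e$, so that the area of $D_E$ is $\int_0^ET$. Set
\[
T_0:=2\pi/\eta,\qquad E_0:=\eta^{10},\qquad \tau:=\eta^{b+13}.
\]

\begin{definition}
A regular level $E$ is {\sl good} if
\[
D_E\subset N_{1/4}(K),\qquad|\nabla H|^2\ge\eta^bH\ \text{ on }D_E,\qquad|T-T_0|\le2\ \text{ on }(0,E].
\]
It is {\sl very good} if
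\[
D_E\subset N_{1/8}(K),\qquad|\nabla H|^2\ge2\eta^bH\ \text{ on }D_E,\qquad|T-T_0|\le1\ \text{ on }(0,E].
\]
\end{definition}

We shall often use two simple facts. If $E$ is good, a path starting in $D_E$ remains in $D_E$ as long as $H\le E$ along it. And if $E+s$ is good, then $N_s(D_E)\subset D_{E+s}$, because $|\nabla H|\le1$.

\begin{lemma}\label{start}
The level $E_0$ is very good, $K\not\subset D_{E_0}$, and
\begin{equation}\label{T0}
|T(e)-T_0|\le C(\eta^{-4}\sqrt e+\eta^{m-3}),\qquad0<e\le E_0 .
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $D^2H$ lie in $[\eta^2/2,1]$ at $0$, and hence in $[\eta^2/4,1]$ on $B(0,\eta^2/4)$. On this disc $\eta^2|z|^2/8\le H\le|z|^2/2$ and $|\nabla H|\ge\eta^2|z|/4$, so $|\nabla H|^2\ge\eta^4H/8$. Thus $E_0$ is regular, and $|z|\le\sqrt{8e}/\eta$ on $D_e$ for $e\le E_0$. In particular $K\not\subset D_{E_0}$, since $R(K)\ge1$.

There is a linear symplectic map $S$, with $\|S^{\pm1}\|\le C\eta^{-1/2}$, which conjugates $DX_H(0)$ to an infinitesimal rotation of speed $\eta+O(\eta^{m-1})$. In the new coordinates the angular speed along $\Gamma_e$ is $\eta+O(\eta^{m-1})+O(\eta^{-2}\sqrt e)$. This gives \eqref{T0}, and the lemma follows.
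\end{proof}

Let $\xi$ be any vector field near $\Gamma_e$ with $dH(\xi)=1$, and let $u$ be a function. The integral $\oint_{\Gamma_e}u\,dt$, taken with respect to the time of the flow, is the flux of $u\xi$ through $\Gamma_e$. By the divergence theorem,
\begin{equation}\label{flux}
\frac d{de}\oint_{\Gamma_e}u\,dt=\oint_{\Gamma_e}\dv(u\xi)\,dt .
\end{equation}
We write $\xi_0:=\nabla H/|\nabla H|^2$.

\begin{lemma}\label{basic}
Let $E$ be good. Then:
\begin{enumerate}
\item $|\nabla H|^2\le2H\le\eta^{3/4}$ on $D_E$;
\item $|g-\phi^1|\le\eta^p$ on $N_\eta(D_E)$;
\item $\|D^k\phi^t\|\le\eta^{-ak}$ on $D_E$, for $|t|\le2T_0$ and $1\le k\le r$;
\item $|T^{(k)}(e)|\le C\eta^{-1}(\eta^be)^{-k}$ for $0<e\le E$ and $1\le k<r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The area of $D_E$ is at least $(T_0-2)E$ and at most $4\pi\eta^{-1/5}$. Hence $2E\le\eta^{3/4}$. For $z\in D_E$ and $0\le s\le1$ we have
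\[
H(z-s\nabla H(z))\le H(z)-(s-s^2/2)|\nabla H(z)|^2.
\]
So this segment stays in $D_E$, where $H\ge0$. Taking $s=1$ gives $|\nabla H|^2\le2H$.

(2) We claim that $|\det D^2H|\le\eta^{1/10}$ on $D_E$. Suppose first that $D^2H(z)$ has an eigenvalue $-\kappa<0$. Choose a unit eigenvector $\zeta$ with $\la\nabla H(z),\zeta\ra\le0$. Then
\[
H(z+s\zeta)\le H(z)-\kappa s^2/2+s^3/6\le H(z),\qquad 0\le s\le\kappa .
\]
The segment stays in $D_E$, so $\kappa^3/3\le E$ and $\kappa\le2\eta^{1/4}$.

Suppose next that both eigenvalues are at least $\kappa:=\eta^{1/10}$. Then $D^2H\ge\kappa/2$ on $B(z,\kappa/2)$. Since $|\nabla H(z)|\le\eta^{3/8}$ is much smaller than $\kappa^2$, the function $H$ has a minimum $z^*$ in this disc. By convexity $z^*\in D_E$, so $z^*=0$. This contradicts $\det D^2H(0)\le2\eta^2$, and the claim follows. By the claim and (1), Proposition \ref{shadow}(3) applies at every point of $N_\eta(D_E)$.

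(3) The flow preserves $X_H$ and $dH$. Hence $D\phi^t\,\xi_0=(\xi_0+s(t)X_H)\circ\phi^t$, where $|s'|\le|[X_H,\xi_0]|/|X_H|\le C|\nabla H|^{-2}$. Along an orbit $|\nabla H|^2$ varies at most by a factor $2\eta^{-b}$. Using the orthogonal frame $(X_H,\xi_0)$ we get $\|D\phi^t\|\le C\eta^{-b}(1+|t|)$. For $|t|\le2T_0$ this is at most $\Lambda_1:=\eta^{-b-2}$.

For $k\ge2$, the derivative $D^k\phi^t$ solves the variational equation with a forcing term. This term is a sum of expressions $D^iX_H(D^{k_1}\phi^t,\dots,D^{k_i}\phi^t)$ with $i\ge2$ and $k_1+\dots+k_i=k$. We have $\|D^iX_H\|\le\eta^{1-i}$ for $i\le r$. Put $\Lambda_2:=T_0\Lambda_1^2/\eta$. Variation of constants and induction on $k$ give $\|D^k\phi^t\|\le C\Lambda_1\Lambda_2^{k-1}\le\eta^{-ak}$.

(4) Apply \eqref{flux} $k$ times with $\xi=\xi_0$, starting from $u=1$. Since $\|D^j\xi_0\|\le C|\nabla H|^{-j-1}$, the resulting integrand is at most $C|\nabla H|^{-2k}$.
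\end{proof}

\begin{lemma}\label{extend}
If $E\ge E_0$ is very good, then $E+3\tau$ is good and $D_{E+3\tau}\setminus D_E\subset N_\eta(\Gamma_E)$.
\end{lemma}

\begin{proof}
On $\Gamma_E$ we have $|\nabla H|\ge\gamma:=(2\eta^bE)^{1/2}$, so $|\nabla H|\ge(1-\eta)\gamma$ on $N_{\eta\gamma}(\Gamma_E)$. Since $6\tau<\eta\gamma^2$, the flow of $\xi_0$ issued from $\Gamma_E$ stays in this neighborhood up to time $3\tau$. It sweeps out a collar whose union with $D_E$ is $D_{E+3\tau}$. On the collar $|\nabla H|^2\ge\eta^b(E+3\tau)$. By \eqref{flux} we have $|T'|\le C\eta^{-b-10}T$ there, so $T$ changes by $O(\eta^2)$.
\end{proof}

\section{Dynamics of almost parabolic pairs}\label{4}

\begin{theorem}\label{step}
Let $(g,K)$ be almost parabolic of angle $\eta$, and let $u:=\eta^{2a+1}$. There is an integer $q\ge2$ such that the pair
\[
g'(w):=u^{-1}g^q(uw),\qquad K':=u^{-1}K
\]
is almost parabolic.
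\end{theorem}

The proof consists in enlarging $D_E$ until it contains $K$. The next three lemmas improve, one at a time, the three conditions in the definition of a good level.

\begin{lemma}\label{follow}
If $E\ge E_0$ is very good and $K\not\subset D_E$, then $D_{E+\tau}\subset N_{1/8}(K)$.
\end{lemma}

\begin{proof}
By Lemma \ref{extend}, $E+3\tau$ is good, and it suffices to show that $\Gamma_E\subset N_{1/16}(K)$.

There are $y\in K$ and $w\in\Gamma_E$ with $|y-w|\le2\eta^p$. This is clear if $K$ meets $\Gamma_E$. Otherwise (T2) gives $y\in K\setminus D_E$ with $g(y)\in D_E$. The point $y':=\phi^{-1}(g(y))$ lies in $D_E\cap B(y,1)$, and $|g(y')-g(y)|\le\eta^p$ by Lemma \ref{basic}(2). Hence $|y'-y|\le2\eta^p$, and the segment $[y',y]$ meets $\Gamma_E$.

Put $y_j:=\phi^{-j}(g^j(y))$ for $0\le j\le T_0+2$. As long as $|y_j-w|<\tau$, the point $g^j(y)=\phi^j(y_j)$ lies in $D_{E+\tau}$. Then Lemma \ref{basic}(2),(3) give $|y_{j+1}-y_j|\le\eta^{p-a}$. By induction, $|y_j-w|\le\eta^{p-a-2}<\tau$ for all these $j$. Consequently $|g^j(y)-\phi^j(w)|\le\eta^{p-2a-2}\le\eta$. The points $g^j(y)$ belong to $K$, and the points $\phi^j(w)$ are $\eta^{3/8}$-dense in $\Gamma_E$ by Lemma \ref{basic}(1).
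\end{proof}

\begin{lemma}\label{notwist}
If $E\ge E_0$ is good and $K\not\subset D_E$, then $|T-T_0|\le\eta^M$ on $(0,E]$.
\end{lemma}

\begin{proof}
In this proof $c$ and $c_1$ denote positive exponents which depend only on $M$ and $\ell$, and not on $p$. The value of $c$ may change from line to line.

Let $e_1:=\eta^{2M+10}$. By \eqref{T0}, $|T-T_0|\le\eta^M/2$ on $(0,e_1]$. So it is enough to show that $\nu:=1/T$ satisfies $|\nu'|\le\eta^{M+3}$ on $[e_1,E]$. Assume that this fails at some $e\in[e_1,E]$.

By Lemma \ref{basic}(4), the derivatives of $\nu$ up to order $\ell+2$ are bounded by $\eta^{-c_1}$ on $[e_1/2,E]$, and we may take $c_1\ge2M$. Put
\[
s:=\eta^{c_1+M+5},\qquad e_*:=e-2s .
\]
Then $e_*-2s\ge e_1/2$ and $|\nu'(e_*)|\ge\eta^{M+3}/2$. Let $N$ be the integer part of $1/(s|\nu'(e_*)|)$, so that $\eta^{-1}\le N\le\eta^{-c}$. Let $h(y):=e_*\pm sy$, with the sign of $\nu'(e_*)$. Let $\sigma$ be an integral curve of $\xi_0$ with $\sigma(e')\in\Gamma_{e'}$, and set
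\[
\Psi(\theta,y):=\phi^{\theta T(h(y))}\big(\sigma(h(y))\big),\qquad(\theta,y)\in\T\times[-2,2].
\]
This is a diffeomorphism onto an annulus in $D_E$, with Jacobian $\pm sT(h(y))$. By Lemma \ref{basic}, the derivatives of $\Psi^{\pm1}$ up to order $\ell+1$ are bounded by $\eta^{-c}$. In this chart the flow is
\[
\Phi^t(\theta,y)=(\theta+t\nu(h(y)),y).
\]
We have $Ns|\nu'(e_*)|=1+O(\eta)$ and $Ns^2\eta^{-c_1}=O(\eta^2)$. Hence $\Phi^N$ is $C\eta$-close in $C^{\ell+1}$ to $(\theta,y)\mapsto(\theta+\beta+y,y)$, with $\beta=N\nu(e_*)$.

The map $g-\phi^1$ is bounded in $C^{2\ell}(N_\eta(D_E))$, and it is at most $\eta^p$ there. By \eqref{interp}, rescaled to discs of radius $\eta$, its $C^\ell$ norm on $D_E$ is at most $C\eta^{p/2-\ell}$. Let $\hat g:=\Psi^{-1}\circ g\circ\Psi$. It follows that for $0\le j<N$ the maps $F_j:=\Phi^{-j-1}\circ\hat g\circ\Phi^j$ are $\eta^{p/2-c}$-close to the identity in $C^\ell$ on $\{|y|<3/2\}$. We require $p$ to be so large that $N\eta^{p/2-c}\le\eta$. By Lemma \ref{comp},
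\[
\hat g^N=\Phi^N\circ F_{N-1}\circ\dots\circ F_0
\]
is then $C\eta$-close in $C^\ell(\T\times[-1,1])$ to the same twist map.

A simple closed curve in the annulus which is not null-homotopic bounds a Jordan domain containing $0$. The image of this domain under $g^N$ contains $0$ and has the same area, so the curve meets its image. By Theorem \ref{Moser}, there is a closed Jordan domain $D\subset D_E$, with $0$ in its interior, such that $g^N(D)=D$. Since $K\not\subset D$, this contradicts (T1).
\end{proof}

The third lemma is the source of all the polynomial bounds. A bound on the period alone would let $\Gamma_e$ pass exponentially close to a saddle. But every close passage makes the period increase, and these contributions cannot cancel.

\begin{lemma}\label{saddles}
If $E\ge E_0$ is good and $|T-T_0|\le\eta^M$ on $(0,E]$, then $|\nabla H|^2\ge2\eta^bH$ on $D_E$.
\end{lemma}

\begin{proof}
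By Lemma \ref{start} we only have to consider $e\in[E_0,E]$. Let $\gamma:=\min_{\Gamma_e}|\nabla H|$. Since $b=101$ and $e\le1$, it suffices to prove that $\gamma\ge\eta^{50}$. We may assume $\gamma\le\eta^{25}$.

By Lemma \ref{basic}(4), $|T''|\le C\eta^{-2b-21}$ on $[E_0/2,E]$. Comparing $T(e)$ with $T(e-\eta^{2b+22})$ we find
\begin{equation}\label{Tprime}
|T'(e)|\le1 .
\end{equation}
Every $z\in\Gamma_e$ satisfies $|z|\ge\eta^5$, and $\Gamma_e$ surrounds $0$. Therefore
\begin{equation}\label{large}
\Gamma_e\not\subset B(z,\eta^5)\qquad\text{for all }z\in\Gamma_e .
\end{equation}

We first describe the set $Z:=\{z\in\Gamma_e:|\nabla H(z)|\le\eta^{24}\}$. Fix $z\in Z$ and write $A=D^2H(z)$. If $|\det A|\le\eta^6$, Lemma \ref{box} applies to $X_H$ with $\mu=\eta^3$. The orbit of $z$ then stays in $B(z,\eta^6)$ for a time $1/(C\eta^3)>T(e)$, contrary to \eqref{large}. So $|\det A|>\eta^6$, and both eigenvalues of $A$ exceed $\eta^6$ in modulus. If $A$ were definite, we would have $H\ne e$ on the circle $\partial B(z,\eta^7)$, again contrary to \eqref{large}. Hence $\det A<-\eta^6$.

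By the inverse function theorem, $H$ has a unique critical point $z^*$ in $B(z,\eta^7)$, and $|z^*-z|\le2\eta^{-6}|\nabla H(z)|\le2\eta^{18}$. Taylor's formula gives
\begin{equation}\label{crit}
H(z^*)-e=-\tfrac12\la A^{-1}\nabla H(z),\nabla H(z)\ra+O(\eta^{-18}|\nabla H(z)|^3).
\end{equation}
We claim that
\begin{equation}\label{above}
H(z^*)>e .
\end{equation}
Let $\zeta$ be a unit eigenvector for the negative eigenvalue of $A$, with $\la\nabla H(z),\zeta\ra\le0$. On $B(z,2\eta^7)$ the second derivative of $H$ in the direction $\zeta$ is at most $-\eta^6/2$. So $H\le e$ on $[z,z+\eta^7\zeta]$, and $H\le e-\eta^{20}/4$ at the second endpoint. If $H(z^*)\le e$, then also $H\le e$ on $[z^*,z^*+\eta^7\zeta]$. On the segment from $z+\eta^7\zeta$ to $z^*+\eta^7\zeta$ the function $H$ varies by $O(\eta^{25})$, so $H\le e$ there too. Then $z^*\ne0$ is a critical point in $D_e$, which is impossible. This proves \eqref{above}.

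We now compute $T'(e)$ by \eqref{flux}, with a field $\xi$ adapted to the saddles. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,\infty)$. Regarding $A=D^2H$ as a function of the point, put
\[
G:=\chi(\eta^{-6}\det A)\,(A^2)^{-1/2}+\big(1-\chi(\eta^{-6}\det A)\big)I .
\]
Then $I\le G\le2\eta^{-6}I$ and $\|DG\|\le C\eta^{-12}$. Let $P:=\la G\nabla H,\nabla H\ra$ and $\xi:=G\nabla H/P$. We have $dH(\xi)=1$ and
\[
\dv\xi=\frac{\tr(GA)}P-\frac{2\la GAG\,\nabla H,\nabla H\ra}{P^2}+O\Big(\frac{\eta^{-18}}{|\nabla H|}\Big).
\]
On $\Gamma_e\setminus Z$ this gives $|\dv\xi|\le C\eta^{-36}/|\nabla H|$. At a point $z\in Z$ we have $\tr(GA)=0$ and $GAG=A^{-1}$. By \eqref{crit},
\begin{equation}\label{div}
\dv\xi(z)=\frac{4(H(z^*)-e)}{P^2}+O\Big(\frac{\eta^{-18}}{|\nabla H|}\Big),
\end{equation}
and the first term is positive by \eqref{above}. Thus $\dv\xi\ge-C\eta^{-36}/\gamma$ on all of $\Gamma_e$.

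Finally, let $z_1\in\Gamma_e$ be a point where $|\nabla H|=\gamma$. The derivative of $|\nabla H|^2$ along the flow vanishes at $z_1$, so $\nabla H(z_1)$ is an eigenvector of $A(z_1)$. By \eqref{crit} and \eqref{above},
\[
H(z_1^*)-e\ge\gamma^2/2-C\eta^{-18}\gamma^3\ge\gamma^2/4 .
\]
For $0\le t\le1$ we have $|\nabla H(\phi^t(z_1))|\le3\gamma$ and $|\phi^t(z_1)-z_1|\le3\gamma$. So these points lie in $Z$ and have the same critical point $z_1^*$. At them $P\le9\eta^{-6}\gamma^2$, and the first term in \eqref{div} is at least $\eta^{12}/(81\gamma^2)$. Integrating over $\Gamma_e$ and using \eqref{Tprime}, we obtain
\[
1\ge T'(e)\ge\frac{\eta^{12}}{81\gamma^2}-\frac{C\eta^{-37}}\gamma .
\]
Hence $\gamma\ge\eta^{49}/C\ge\eta^{50}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
The level $E_0$ is very good and $K\not\subset D_{E_0}$. Suppose that $E\ge E_0$ is very good. Then $E+3\tau$ is good by Lemma \ref{extend}. If moreover $K\not\subset D_{E+\tau}$, then $E+\tau$ is very good by Lemmas \ref{follow}, \ref{notwist} and \ref{saddles}. Good levels are bounded, so after finitely many steps we reach $E\ge E_0$ such that
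\[
E+3\tau\ \text{is good},\qquad K\not\subset D_E,\qquad K\subset D_{E+\tau}.
\]

By Lemma \ref{notwist}, $|T-T_0|\le\eta^M$ on $(0,E]$. To extend this estimate to $[E,E+3\tau]$, we compare $T-T_0$ with its interpolation polynomial at the $M$ points $E-i\tau$, $0\le i<M$. By Lemma \ref{basic}(4), the error is at most $C\tau^M\eta^{-1}\eta^{-(b+10)M}\le\eta^M$. Therefore $|T-T_0|\le C\eta^M$ on $(0,E+3\tau]$, and
\begin{equation}\label{period}
|\phi^{T_0}-\id|\le C\eta^M\qquad\text{on }D_{E+3\tau}.
\end{equation}

For $j\ge0$ let $t_j\in[-T_0/2,T_0/2)$ be congruent to $j$ modulo $T_0$, and define on $D_{E+2\tau}$
\[
F_j:=\phi^{-t_{j+1}}\circ g\circ\phi^{t_j}.
\]
Since $t_{j+1}$ equals $t_j+1$ or $t_j+1-T_0$, Lemma \ref{basic}(2),(3) and \eqref{period} give
\[
|F_j-\id|\le\eta^{p-a}+C\eta^M\le C\eta^M,\qquad\|D^rF_j\|\le C\eta^{-2ar}.
\]
Note that $N_{2u}(K)\subset N_\tau(K)\subset D_{E+2\tau}$. On $N_2(K')$ the rescaled maps $\tilde F_j(w):=u^{-1}F_j(uw)$ satisfy
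\[
|\tilde F_j-\id|\le C\eta^M/u,\qquad\|D^r\tilde F_j\|\le Cu^{r-1}\eta^{-2ar}=C\eta^r/u .
\]
As $r\ge M$, \eqref{interp} yields
\begin{equation}\label{Fj}
\|\tilde F_j-\id\|_{C^r(N_2(K'))}\le C\eta^M/u=C\eta^{d+1}.
\end{equation}
There is no loss of derivatives in this estimate.

By Dirichlet's theorem there is an integer $1\le q\le\eta^{-d}$ such that $q/T_0$ is within $\eta^d$ of $\Z$. Then $|t_q|\le T_0\eta^d$ and $q\ge2$. Let $\tilde\phi^t$ be the flow of the rescaled field $u^{-1}X_H(uw)$. On $N_1(K')$ we have
\[
g'=\tilde\phi^{t_q}\circ\tilde F_{q-1}\circ\dots\circ\tilde F_0 .
\]
By \eqref{Fj} and Lemma \ref{comp}, the composition of the $\tilde F_j$ is $C\eta$-close to $\id$ in $C^r(N_1(K'))$. The rescaled field has $C^r$ norm at most $1/u$, by Proposition \ref{shadow}(2), and $|t_q|/u\le\eta$. So $\tilde\phi^{t_q}$ is also $C\eta$-close to $\id$ in $C^r$. Hence
\[
\|g'-\id\|_{C^r(N_1(K'))}\le C\eta\le\eps_0 .
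\]

The eigenvalues of $Dg'(0)$ are $e^{\pm i\eta'}$, with $\eta'=|t_q|\eta\le2\pi\eta^d\le\eta_0$ and $\eta'/\pi\notin\Q$. By the choice of $d$,
\[
1\le R(K')\le\eta^{-1/10-2a-1}\le(\eta')^{-1/10}.
\]
Finally $K'$ is tied to the origin for $g'$, and the proof is complete.
\end{proof}

\subsection{Rigidity and absence of converging orbits}

\begin{proof}[Proof of Theorem \ref{rigid}]
After a linear change of coordinates, $Df(0)$ is a rotation. Cutting off a generating function of $Df(0)^{-1}\circ f$, we may assume that $f$ is an area preserving $C^r$ diffeomorphism of the whole plane. Choose $Q_0\ge1$ such that $Df^{Q_0}(0)$ is a rotation by an angle $\pm\eta$ with $0<\eta\le\min(\eta_0,\eps_0/4)$. Choose $\rho>0$ such that, for all $0<u\le\rho$, the map $w\mapsto u^{-1}f^{Q_0}(uw)$ is $\eps_0$-close to $\id$ in $C^r(B(0,2))$. If $0$ is unstable, we also require that $B(0,2\rho)$ contain no forward invariant neighborhood of $0$. Set $U:=B(0,\rho)$.

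Let $K\ne\{0\}$ be as in the statement. We check that it is tied to the origin. Let $n$ and $D$ be as in Definition \ref{tied}.

In case (1), some point $y$ of the orbit lies outside $D$. The $f$-orbit of $y$ accumulates at $0$. Since $0$ is fixed, so does its $f^n$-orbit, which therefore enters $D$. This gives both (T1) and (T2).

In case (2), $K$ meets $\partial D$ because it is connected. If $f^n(D)=D$, then $\bigcap_{j=0}^{n-1}f^j(D)$ is an invariant neighborhood of $0$ contained in $B(0,2\rho)$, which we have excluded.

Put $u_0:=R(K)$. The pair formed by $w\mapsto u_0^{-1}f^{Q_0}(u_0w)$ and $u_0^{-1}K$ is almost parabolic. Applying Theorem \ref{step} repeatedly, we get $Q_n\to\infty$ and $u_n\to0$ such that all the pairs formed by $w\mapsto u_n^{-1}f^{Q_n}(u_nw)$ and $u_n^{-1}K$ are almost parabolic. In particular $|f^{Q_n}-\id|\le\eps_0u_n$ on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainintro}]
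Suppose that $f^j(z)\to0$ as $j\to+\infty$. Replacing $z$ by an iterate, we may assume that the closure $K$ of its forward orbit lies in $U$. By Theorem \ref{rigid}, $z=\lim f^{Q_n}(z)=0$. For backward orbits, apply this to $f^{-1}$.
\end{proof}

\section{Final remarks}\label{final}

\subsection{Periodic orbits of Hamiltonian flows}

\begin{corollary}
Let $\gamma$ be a non-constant periodic orbit of a $C^\infty$ Hamiltonian on a four-dimensional symplectic manifold, with transverse multipliers $e^{\pm2\pi i\alpha}$, $\alpha\in\R\setminus\Q$. Then no other orbit is asymptotic to $\gamma$ in the future or in the past.
\end{corollary}

\begin{proof}
An asymptotic orbit has the same energy as $\gamma$. In Darboux coordinates on a transversal inside this energy level, the return map satisfies the hypotheses of Theorem \ref{mainintro}.
\end{proof}

In particular, on a smooth Riemannian surface no geodesic spirals towards an irrationally elliptic closed geodesic.

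\subsection{Hedgehogs of area preserving germs}

Theorem \ref{rigid} provides a conservative counterpart of the hedgehogs of \cite{PM2}.

\begin{corollary}
Let $f$ be as in Theorem \ref{mainintro}, and assume that $0$ is unstable. Then every sufficiently small closed disc $B$ centered at $0$ contains a continuum $K$ which joins $0$ to $\partial B$, satisfies $f(K)=K$, and on which a sequence of iterates $f^{Q_n}$, $Q_n\to\infty$, converges uniformly to the identity.
\end{corollary}

\begin{proof}
The argument for the existence of $K$ is due to Birkhoff \cite{Bi}. Let $K_n$ be the component of $0$ in $\bigcap_{j=0}^nf^{-j}(B)$. Suppose that $K_n$ misses $\partial B$ for some $n\ge1$. Then $f(K_n)=K_{n-1}\supset K_n$. The two sets have the same area, hence the same interior. This interior is an invariant neighborhood of $0$ in $B$, contrary to instability. So $K:=\bigcap K_n$ is a continuum meeting $\partial B$, with $f(K)\subset K$. Theorem \ref{rigid} gives $f^{Q_n}\to\id$ on $K$, and this forces $f(K)=K$.
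\end{proof}

\subsection{What remains open}

In \cite[Section 3.2]{FK2} it is also asked whether an area preserving map with an irrationally elliptic fixed point can be topologically mixing. Our argument does not decide this, because the sets on which we obtain rigidity may have empty interior. The value of $r$ given by the proof is very large, and we have made no attempt to find the optimal one.

\end{document}
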